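\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Le}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Ar}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\ba}{\bar a}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arcosh}{arcosh}

\begin{document}

\begin{center}
{\LARGE Willmore minimizers with small isoperimetric ratio:\\[2mm]
sharp energy, Fekete points and symmetry}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
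\end{center}

\begin{quote}
{\bf Abstract:} We expand the least Willmore energy of surfaces of genus $g$ to second order as the prescribed isoperimetric ratio tends to zero. The $g+1$ necks of the minimizers converge to points of least logarithmic energy on the sphere. For $g\le5$ and $g=11$ the minimizer of small isoperimetric ratio is unique, and we determine its symmetry group. In particular, such minimizing spheres and tori are surfaces of revolution.

\medskip
{\bf Key words:} Willmore functional, Canham problem, catenoidal necks, Fekete points.

\medskip
{\bf MSC:} 53A05, 49Q10, 35B40, 31C20
\end{quote}

\section{Introduction}

In the model of Canham \cite{Ca} and Helfrich \cite{H}, a lipid vesicle is a closed surface $\Sigma\subset\R^3$ of least bending energy among surfaces with the same topology, area $\Ar$ and enclosed volume $\V$. If the spontaneous curvature vanishes, this amounts to minimizing the Willmore energy $\W$ at a given value of the isoperimetric ratio $I$, where
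\[
\W(\Sigma)=\frac14\int_\Sigma|\vec H|^2\,d\mathcal H^2,\qquad
I(\Sigma)=(6\sqrt\pi)^{1/3}\,\frac{\V(\Sigma)^{1/3}}{\Ar(\Sigma)^{1/2}}.
\]
For $\sigma\in(0,1)$ let $\M_{g,\sigma}$ be the class of closed, connected, smoothly embedded surfaces of genus $g$ with $I=\sigma$, and put
\[
\beta_g(\sigma)=\inf_{\Sigma\in\M_{g,\sigma}}\W(\Sigma).
\]
Schygulla \cite{Schy} proved that $\beta_0(\sigma)$ is attained, that $\beta_0$ is continuous and strictly decreasing, and that $\beta_0(\sigma)\to8\pi$ as $\sigma\to0$. By work of Keller, Mondino and Rivi\`ere \cite{KMR}, Mondino and Scharrer \cite{MS}, Scharrer \cite{Sc}, and Kusner and McGrath \cite{KM}, the infimum is attained and is less than $8\pi$ for all $g$ and $\sigma$.

We study these minimizers for small $\sigma$. Put $n=g+1$, and define $h$, $\alpha\in(0,2/e)$ and $L$ by
\begin{equation}\label{hal}
h=\frac{\sqrt2}{3}\,\sigma^3=\alpha L,\qquad L=\log\frac2\alpha .
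\end{equation}
The logarithmic energy of $n$ points on the unit sphere is
\[
E(p_1,\dots,p_n)=-\sum_{i\ne j}\log|p_i-p_j| .
\]
We write $E_n$ for its minimum, so that $E_1=0$. The minimizers are called \emph{Fekete configurations}; they are the subject of Smale's seventh problem \cite{Sm}.

\begin{Thm}\label{T1}
For every $g\ge0$ we have, as $\sigma\searrow0$,
\[
\beta_g(\sigma)=8\pi-2\pi\alpha^2\Big(nL-E_n+\frac n2+\Big(\frac14-\log2\Big)n^2+o(1)\Big).
\]
In particular $\ 8\pi-\beta_g(\sigma)\sim\dfrac{4\pi(g+1)}{27}\,\dfrac{\sigma^6}{|\log\sigma|}$.
\end{Thm}

Call $\Sigma\in\M_{g,\sigma}$ \emph{normalized} if $\Ar(\Sigma)=8\pi$ and $\int_\Sigma x\,d\mathcal H^2=0$. Then $\V(\Sigma)=8\pi h$. For $p,\omega\in\Sp$ let $G_p(\omega)=\log|\omega-p|+\kappa$, where $\kappa=\frac12-\log2$.

\begin{Thm}\label{T2}
Let $\Sigma_k\in\M_{g,\sigma_k}$ be normalized minimizers with $\sigma_k\to0$. Along a subsequence there are a Fekete configuration $\bar p=(\bar p_1,\dots,\bar p_n)$ and points $y_{i,k}\to\bar p_i$ such that:
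\begin{itemize}
\item[(a)] $(\Sigma_k-y_{i,k})/\alpha_k$ converges locally smoothly to the catenoid with centre $0$, waist radius $1$ and axis $\R\bar p_i$.
\item[(b)] Away from the $\bar p_i$, the surface $\Sigma_k$ consists of two radial graphs $|x|=\exp(\pm u_{\pm,k})$, and locally smoothly on $\Sp\setminus\{\bar p_1,\dots,\bar p_n\}$
\[
\frac{u_{\pm,k}-h_k}{\alpha_k}\to v:=\sum_{i=1}^n\Big(G_{\bar p_i}+\frac34\langle\bar p_i,\cdot\,\rangle\Big).
\]
\end{itemize}
\end{Thm}

A Fekete configuration is \emph{nondegenerate} if the kernel of the Hessian of $E$ consists of infinitesimal rotations.

\begin{Thm}\label{T3}
Suppose that the Fekete configuration of $g+1$ points is unique up to $O(3)$ and nondegenerate. Then for all sufficiently small $\sigma$ the minimizer in $\M_{g,\sigma}$ is unique up to similarities, and its symmetry group is conjugate to that of the configuration.

The hypothesis holds for $g\le5$ and $g=11$. Thus for small $\sigma$ the minimizer
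\begin{itemize}
\item is a surface of revolution if $g=0$;
\item is a surface of revolution with an equatorial mirror plane if $g=1$;
\item has the symmetry group of the equilateral triangle, the regular tetrahedron, the triangular bipyramid, the regular octahedron or the regular icosahedron if $g=2,3,4,5$ or $11$, respectively.
\end{itemize}
\end{Thm}

The limit $\sigma\to0$ was first studied by Schygulla \cite{Schy}, who obtained a double sphere. Kuwert and Li \cite{KL} found the catenoidal neck for $g=0$. Scharrer, Schlierf and West \cite{SSW} recently found two spheres and $g+1$ catenoids for $g\ge1$; their classification allows necks of different sizes which collide. The comparison surfaces of \cite{KM} have necks of radius $\tau$ and energy at most $8\pi-n\pi\tau^2|\log\tau|$. We know of no earlier lower bound beyond $8\pi-o(1)$.

Scharrer \cite{Sc} suggested that the necks obey a balancing condition and become antipodal for tori, which Theorem \ref{T2} confirms. Kusner and McGrath \cite{KM} asked whether minimizers with small $\sigma$ have particular symmetries. Theorem \ref{T3} answers this for the genera listed. It also shows that for small $\sigma$ the axially symmetric minimizers of Metsch \cite{Me} are those of \cite{Schy}. Interacting necks have been observed in experiments \cite{MBF}, and polyhedral shapes in simulations of a related model \cite{No}.

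Our threshold for $\sigma$ is not explicit, and we do not decide whether the minimizing spheres are axially symmetric for every $\sigma$. Uniqueness for every $\sigma$ is not expected, since the computations in \cite{SBL} show discontinuous changes of shape.

Section 2 contains the upper bound. It refines the construction of \cite{KM}, which is based on the linearized doubling of Kapouleas \cite{Ka}. In Section 3 we prove the matching lower bound by extracting a renormalized energy, in the spirit of \cite{BBH}. In Section 4 we blow up the difference of two minimizers. There we use the conservation laws that come from M\"obius invariance \cite{Ri,Be}; one of them was applied to the neck in \cite{KL}. The appendix contains the quoted results and two auxiliary lemmas.

\section{Upper bound for the infimum}

All symbols $o(\cdot)$ refer to $\sigma\to0$. We often use that $h^{1+c}L^j=o(\alpha)$ for fixed $c,j>0$.

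Writing $x=e^t\omega$, we identify $\R^3\setminus\{0\}$ conformally with the Riemannian product $\Sp\times\R$. Unless they are called Euclidean, the normal $\nu$, the second fundamental form $A$, its trace $H$ and the area measure $\mu$ refer to the product metric. The normal points out of the enclosed region $\Omega$, and $\nu_t=\langle\nu,\partial_t\rangle$. The sectional curvature of the tangent plane is $\nu_t^2$, and $\partial_t$ is parallel. With conformal invariance this gives
\begin{equation}\label{cyl}
\W(\Sigma)=\int_\Sigma\Big(\frac{H^2}4+\nu_t^2\Big)d\mu,\qquad|\nabla t|^2=1-\nu_t^2,\qquad\nabla^2t=\nu_tA .
\end{equation}
By the energy of a part of $\Sigma$ we mean its contribution to this integral. A graph $t=\pm u$ over $D\subset\Sp$ with $\pm\nu_t>0$ has $H=\diver\Phi$, where $\Phi=\nabla u/\sqrt{1+|\nabla u|^2}$. Its energy is
\begin{equation}\label{graph}
\int_D\Big(\frac{H^2}4\sqrt{1+|\nabla u|^2}+\frac1{\sqrt{1+|\nabla u|^2}}\Big)\ \ge\ |D|+\int_D\Big(\frac{H^2}4-\frac{|\nabla u|^2}2\Big).
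\end{equation}

The kernel of $\PP=\Delta(\Delta+2)$ on $\Sp$ consists of the affine functions $c+\langle e,\omega\rangle$. The form
\[
Q(w)=\frac14\int_{\Sp}(\Delta w)^2-\frac12\int_{\Sp}|\nabla w|^2
\]
is equivalent to the squared $W^{2,2}$-norm modulo affine functions. The function $G_p$ has mean zero and satisfies $\Delta G_p=2\pi\delta_p-\frac12$.

Given $m\le n$ distinct points $p_i\in\Sp$, numbers $a_i$ and radii $\rho_i$, let $D_i=\{|\omega-p_i|<\rho_i\}$, so that $|D_i|=\pi\rho_i^2$. Put
\[
D=\Sp\setminus\bigcup_iD_i,\qquad U=\sum_ia_iG_{p_i},\qquad S_i=\kappa\sum_ja_j+\sum_{j\ne i}a_j\log|p_i-p_j| .
\]
For positive $a_i$ and $c\in\R$ define
\[
\RR_c(a,p)=\sum_i\Big(2ca_i-a_i^2\log\frac2{a_i}+\frac{a_i^2}2+a_iS_i\Big)-\frac14\Big(\sum_ia_i\Big)^2 .
\]
With $a_i=\alpha x_i$ we obtain from \eqref{hal}
\begin{equation}\label{Rx}
\begin{split}
\alpha^{-2}\RR_h(a,p)={}&mL-L\sum_i(x_i-1)^2+\sum_ix_i^2\Big(\log x_i+\frac12\Big)\\
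&+\sum_{i\ne j}x_ix_j\log|p_i-p_j|+\Big(\frac14-\log2\Big)\Big(\sum_ix_i\Big)^2 .
\end{split}
\end{equation}
The following computation serves for both the upper and the lower bound.

\begin{Le}\label{red}
Assume $\alpha\le\ba\le Ch$, $|a_i|\le C\ba$, $h^2\le\rho_i\le h^{1/5}$, and $\rho_i=o(|p_i-p_j|)$ for $i\ne j$. Let $w$ have mean zero and $\|w\|_{W^{2,2}(\Sp)}\le Ch$. Then
\begin{equation}\label{bdry}
U+w=a_i\log\rho_i+S_i+w(p_i)+o(\ba)\quad\text{on }\partial D_i,
\end{equation}
and the quantity $\mathcal D=\frac12\int_D|\nabla(U+w)|^2-\frac14\int_{\Sp}(\Delta w-\frac12\sum a_i)^2$ satisfies
\begin{equation}\label{def1}
\mathcal D=-\pi\sum_ia_i\big(a_i\log\rho_i+S_i+2w(p_i)\big)-\frac\pi4\Big(\sum_ia_i\Big)^2-Q(w)+o(\ba^2).
\end{equation}
If moreover $a_i>0$ and, for some numbers $c$ and $t_i$,
\begin{equation}\label{match}
c+S_i+w(p_i)=t_i+a_i\log(2/a_i)+o(\ba)\quad\text{for all }i,
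\end{equation}
then
\begin{equation}\label{def2}
\mathcal D+\pi\sum_ia_i^2\Big(\frac12+\log\frac{2\rho_i}{a_i}\Big)=\pi\RR_c(a,p)-2\pi\sum_ia_it_i-Q(w)+o(\ba^2).
\end{equation}
\end{Le}

\begin{proof}
We have $\|\nabla w\|_{L^4}\le Ch$, so $w$ oscillates by $O(h\rho_i^{1/2})$ on $D_i$. For $j\ne i$ the function $G_{p_j}$ oscillates by $o(1)$ there. This gives \eqref{bdry}, and the same formula without $w$.

The flux of $\nabla U$ out of $D_i$ is $2\pi a_i+O(\ba\rho_i^2)$. Moreover $\int_{\partial D_i}|\nabla U|\le C\ba$ and $\int_DU=O(\ba L\max\rho_i^2)$. Green's formula therefore yields
\[
\int_D|\nabla U|^2=-2\pi\sum_ia_i(a_i\log\rho_i+S_i)+o(\ba^2).
\]
In the terms containing $\nabla w$ we may replace $D$ by $\Sp$ at a cost of $O(h^2\max\rho_i^{1/2})$. Since $\int_{\Sp}\nabla U\cdot\nabla w=-2\pi\sum a_iw(p_i)$, we get \eqref{def1}. Eliminating $w(p_i)$ by \eqref{match} gives \eqref{def2}.
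\end{proof}

\begin{Le}\label{upper}
The formula in Theorem \ref{T1} holds with ``$\le$''.
\end{Le}

\begin{proof}
Fix a Fekete configuration $p$ and let
\[
a_i=\alpha+\frac\alpha L\Big(n\kappa+\sum_{j\ne i}\log|p_i-p_j|\Big).
\]
Then $a_i\log(2/a_i)=h+S_i+O(\alpha/L)$. As $p$ is critical for $E$, also $\sum_{j\ne i}a_j\nabla G_{p_j}(p_i)=O(\alpha/L)$. Hence we can choose $w=O(\alpha/L)$ in a fixed finite-dimensional space of smooth functions of mean zero, depending continuously on $h$, such that
\[
h+U+w=a_i\log(2r/a_i)+O(\alpha r^2)\quad\text{near }p_i,\qquad r=|\omega-p_i| .
\]
In particular \eqref{match} holds with $c=h$ and $t_i=0$.

Let $\rho_i=\rho=\alpha^{1/4}$. Define $u=a_i\arcosh(r/a_i)$ for $a_i\le r\le\rho$, and $u=h+U+w$ outside the discs $\{r<2\rho\}$. In between, interpolate with a cutoff function. There the two functions differ by a term whose derivatives of order $j\le2$ are $O(\alpha\rho^{2-j})$. Since $u>0$ on $D$, the graphs $t=\pm u$ form a smooth embedded surface $\Sigma$ of genus $n-1$.

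On the neck $r=a_i\cosh(t/a_i)$ one computes
\[
\nu_t^2=\frac{1-a_i^2/r^2}{1-a_i^2/4},\qquad H^2=\frac{a_i^2}{4-a_i^2}.
\]
The area element of $\Sp$ is $r\,dr\,d\theta$. So each half of the neck has energy
\begin{equation}\label{neck}
\pi\rho_i^2-\pi a_i^2\Big(\frac12+\log\frac{2\rho_i}{a_i}\Big)+o(a_i^2).
\end{equation}
On $D$ we have $r|\nabla u|+r^2|\nabla^2u|\le C\alpha$. Thus replacing the left side of \eqref{graph} by the right side, and $H$ by $\Delta u$, costs $O(\alpha^4\rho^{-4})=o(\alpha^2)$. The interpolation costs $O(\alpha^2\rho^2)$. Hence each graph over $D$ has energy $|D|-\mathcal D+o(\alpha^2)$, and \eqref{def2} gives
\[
\W(\Sigma)=8\pi-2\pi\RR_h(a,p)+o(\alpha^2).
\]
By \eqref{Rx} this is the value claimed.

Finally $\V(\Sigma)=8\pi h+o(\alpha)$ and $\Ar(\Sigma)=8\pi+O(h^2)$, so that $\frac{\sqrt2}3I(\Sigma)^3=h+o(\alpha)$. By continuity we reach the ratio $\sigma$ exactly after changing the parameter $h$ of the construction by $o(\alpha)$. This changes the expansion by $o(\alpha^2)$.
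\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}

Let $\Sigma=\Sigma_k$ be normalized minimizers with $\sigma_k\to0$. We drop the index $k$ and pass to subsequences without comment. Constants are independent of $k$. By Alexandrov's theorem $\Sigma$ is not critical for $I$. Hence there is a multiplier $\Lambda$ with
\begin{equation}\label{EL}
\delta\W=\Lambda\,\delta\V+\gamma\,\delta\Ar,\qquad\gamma=-\tfrac32h\Lambda .
\end{equation}
The first lemma is close to results of \cite{Schy,KL,SSW}. We prove it in the form we need.

\begin{Le}\label{blow}
The surfaces $\Sigma$ converge to $\Sp$ in Hausdorff distance, and as varifolds with multiplicity two. There are at least one and at most $n$ points $y_i$, with scales $b_i\to0$ and $|y_i-y_j|/(b_i+b_j)\to\infty$ for $i\ne j$, such that:
\begin{itemize}
\item[(i)] $(\Sigma-y_i)/b_i$ converges locally smoothly to a catenoid with centre $0$ and waist radius $1$.
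\item[(ii)] With $r_i=|x-y_i|+b_i$ and $r=\min r_i$ we have $r^{j+1}|\nabla^jA|\le C_j$ for all $j\ge0$.
\item[(iii)] If $\lambda\to0$ and $b_i/\lambda\to0$, then $(\Sigma-y_i)/\lambda$ subconverges to a plane of multiplicity two, smoothly away from the limits of the points $(y_j-y_i)/\lambda$.
\end{itemize}
\end{Le}

\begin{proof}
In this proof all quantities are Euclidean; (ii) is equivalent in the two metrics. We refer to (A1)--(A6) in Appendix A.

By (A1) the diameters are bounded, and $\Sigma$ converges to an integral varifold of mass $8\pi$ and energy at most $8\pi$. Since $|\Omega|\to0$, its multiplicity is even by (A2). Half of it has energy at most $4\pi$ and is a round sphere by (A3). The normalization makes this sphere $\Sp$. Hausdorff convergence follows from (A1).

The limit has energy exactly $8\pi$, so $|\vec H|^2\mathcal H^2\llcorner\Sigma$ does not concentrate at points. By (A1), every blow-up limit of $\Sigma$ is therefore stationary, with mass at most $2\pi\rho^2$ in each ball of radius $\rho$.

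Next we bound $\Lambda$. By the Gauss--Bonnet theorem
\begin{equation}\label{GB}
\int_\Sigma|A|^2\,d\mathcal H^2<16\pi+8\pi n .
\end{equation}
So there is a ball of fixed radius, centred on $\Sigma$, in which $\int|A|^2$ is as small as we please. Take the component through the centre given by (A4). Vary this component alone by $\eta e$, where $\eta$ is a cutoff function and $e$ is normal to the plane in (A4). Then $|\delta\V|\ge c>0$ and $|\delta\W|+|\delta\Ar|\le C$. Hence $\Lambda$ is bounded, and (A5) applies.

If $|A|$ were bounded, $\Sigma$ would be a connected double cover of $\Sp$, which is impossible. Let $y_1$ be a maximum point of $|A|$. If $y_1,\dots,y_m$ have been chosen and $|A|\dist(\cdot,\{y_1,\dots,y_m\})$ is unbounded, let $y_{m+1}$ be a maximum point of this function. Rescaling at $y_i$ by $|A(y_i)|$ gives a nonflat, complete, embedded minimal surface of finite total curvature. It has at most two ends, counted with multiplicity, so it is a catenoid by (A6).

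By construction the distance of two such points is large compared with both scales. Each catenoid contributes $8\pi$ to \eqref{GB}, and the double sphere contributes $16\pi$. So the process stops after at most $n$ steps. Move $y_i$ to the centre of its catenoid and let $b_i$ be the waist radius. Then (i) holds and $r|A|\le C$, which gives (ii) by (A5).

In (iii) the limit has density at least two at $0$, by (i) and (A1). As all its area ratios are at most two, it is a cone. By (ii) and the maximum principle its support is smooth and embedded off a finite set. Hence it is a double plane.
\end{proof}

Away from the limits of the $y_i$, the surface $\Sigma$ thus consists of two graphs $t=u_+$ and $t=-u_-$. Here $u_\pm\to0$ smoothly, $u_++u_->0$, and $\Omega$ lies between the graphs.

\begin{Le}\label{height}
We have $\|t\|_{L^\infty(\Sigma)}+\|\nabla t\|_{L^2(\Sigma)}+\|H\|_{L^2(\Sigma)}\le Ch$. Moreover $\int_\Sigma t\,\ell(\omega)\,d\mu=O(h^2)$ for every affine function $\ell$.
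\end{Le}

\begin{proof}
Let $\varepsilon=\|t\|_{L^2}+\|H\|_{L^2}$. Since $\int\nu_t^2\,d\mu\to8\pi$, \eqref{cyl} shows that $\varepsilon\to0$. The Michael--Simon inequality \cite{MiS} then gives $\|f\|_{L^2}\le C\|f\|_{W^{1,1}}$ on $\Sigma$. From $\Delta t=\nu_tH$ and Moser iteration we get $\|t\|_{L^\infty}+\|\nabla t\|_{L^2}\le C\varepsilon$.

Thus $u_\pm/\varepsilon\to v_\pm$ weakly in $W^{2,2}_{loc}$ on the punctured sphere. The $v_\pm$ are bounded and $\Delta v_\pm\in L^2$, so $v_\pm\in W^{2,2}(\Sp)$. For $0\le\eta\le1$ we have
\[
\int\eta^2|\nabla t|^2\,d\mu\le C\varepsilon^2\big(\|\nabla\eta\|_{L^2}^2+\|\eta\|_{L^2}\big).
\]
Logarithmic cutoff functions show that $\varepsilon^{-2}|\nabla t|^2\mu$ does not concentrate at the punctures. In particular the set $S=\{|\nu_t|\le\frac12\}$ has $\mu(S)=o(\varepsilon^2)$.

Let $\vartheta(\omega)$ be the number of points of $\Sigma$ over $\omega$, which is even almost everywhere, and let $Z_0=\{\vartheta=0\}$. Choose a smooth $\chi$ with $\chi=0$ on $[0,\frac14]$ and $\chi=1$ on $[\frac12,1]$. Let $f(\omega)$ be the sum of $\chi(|\nu_t|)$ over the points over $\omega$. Then $f$ is smooth, vanishes on $Z_0$, and equals $2$ on most of $\Sp$. The Sobolev inequality on $\Sp$ and the area formula give
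\[
|Z_0|\le C\Big(\int_{\Sp}|\nabla f|\Big)^2\le C\Big(\int_S|A|\,d\mu\Big)^2\le C\mu(S)=o(\varepsilon^2).
\]
Now $\int|\nu_t|\,d\mu=\int_{\Sp}\vartheta$ and $|\nu_t|-\nu_t^2\le\frac12|\nabla t|^2$. So $\W(\Sigma)<8\pi$ implies
\begin{equation}\label{basic}
\frac14\int H^2d\mu+\int_{\Sp}(\vartheta-2)_+\le\frac12\int|\nabla t|^2d\mu+2|Z_0| .
\end{equation}
Divide by $\varepsilon^2$ and pass to the limit. We find $Q(v_+)+Q(v_-)\le0$. Hence the $v_\pm$ are affine, and $\varepsilon^{-2}\int H^2d\mu\to\sum_\pm\int(\Delta v_\pm)^2$. By the definition of $\varepsilon$, they do not both vanish.

From \eqref{basic} we also get $\int|\vartheta-2|\le C\varepsilon^2$, and therefore $\int_\Sigma\ell\,d\mu=2\int_{\Sp}\ell+O(\varepsilon^2)$. The normalization reads $\int e^{2t}d\mu=8\pi$ and $\int e^{3t}\omega\,d\mu=0$. It follows that $\int t\ell\,d\mu=O(\varepsilon^2)$. Thus $v_+=v_-$, and this function is nonnegative and not zero. Consequently $8\pi h=|\Omega|\ge c\varepsilon$.
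\end{proof}

In particular $b_i\le Ch$. We do not yet know a lower bound for $b_i$, so we set very small necks aside. Choose $s=h^\theta$ with $\theta\in(\frac32,\frac74)$ such that each of the finitely many ratios $b_i/s$ and $|y_i-y_j|/s$ tends to $0$ or to $\infty$. Call $i$ \emph{large} if $b_i/s\to\infty$, and \emph{small} otherwise. From each cluster of small indices with $|y_i-y_j|=o(s)$ keep only one, and redefine its scale as $b_i=s$. Redefine $r_i$ and $r$ accordingly.

Now all $b_i\ge h^{7/4}$. The separation of the $y_i$ and Lemma \ref{blow}(iii) remain valid, and (ii) holds on $\Sigma^\circ=\Sigma\setminus\bigcup_{i\text{ small}}B_s(y_i)$. For small $i$, the surfaces $(\Sigma-y_i)/b_i$ converge to a double plane, smoothly away from $0$.

\begin{Le}\label{tilt}
On $\Sigma$ we have $|\nabla t|\le C\sum_i(b_i/r_i)^{1/2}$.
\end{Le}

\begin{proof}
Interpolating on balls of radius $cr$ between Lemma \ref{height} and Lemma \ref{blow}(ii), we get
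\begin{equation}\label{interp}
r|H|+r^2|\nabla H|+r|\nabla t|+r^2|\nabla^2t|\le Ch^{15/16}\quad\text{on }\Sigma^\circ .
\end{equation}
We first show that
\begin{equation}\label{Adecay}
|A|\le C\varpi\quad\text{on }\Sigma^\circ,\qquad\text{where }\varpi=r^{-1/2}\sum_ib_i^{1/2}r_i^{-1}.
\end{equation}
Note that $r\varpi\ge ch^{7/8}$. Suppose that the maximum of $|A|/\varpi$, attained at $x_0$, tends to infinity, and let $\lambda=r(x_0)=r_i(x_0)$. By \eqref{interp} we have $\lambda\to0$. Since $r|A|\le C$, also $b_i/\lambda\to0$. So Lemma \ref{blow}(iii) applies. After rescaling, the sheet through $x_0$ converges smoothly to a plane minus a finite set $F$, and $x_0$ converges to a point $z_0\notin F$.

With $d=\dist(z,F)$, the tensor $A/|A(x_0)|$ is asymptotically bounded on this sheet by
\[
d^{-1/2}\big(1+|z-z_0|/d\big).
\]
The Codazzi equation for the tracefree part reads $\diver A^\circ=\frac12\nabla H+O(|\nabla t|)$. We have $h^{15/16}=o(\lambda|A(x_0)|)$. So by \eqref{interp} and elliptic estimates, $A/|A(x_0)|$ converges locally uniformly to a symmetric tracefree tensor $\bar A$ with $|\bar A(z_0)|=1$.

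In product normal coordinates at $x_0$, the ordinary and covariant derivatives of $\nu$ differ by $O(\lambda|\nabla t|)$. Hence $(\nu-\nu(x_0))/(\lambda|A(x_0)|)$ converges to a single-valued map $f$ with $df=-\bar A$. This map is antiholomorphic. As $|df|=O(d^{-3/2})$ near $F$, its singularities are removable. As $df\to0$ at infinity, $df=0$. This contradiction proves \eqref{Adecay}.

The same blow-up shows, by contradiction, that there is $\delta>0$ with the following property for large $k$. If $r(x)\le\delta$ and $b_i\le\delta r_i(x)$ for all $i$, then $x$ can be joined within $\Sigma^\circ\cap\{r\ge\delta r(x)\}$, by a path of length at most $r(x)/\delta$, to a point where $r=2r(x)$.

To prove the lemma at $x$, we may assume that all $b_i/r_i(x)$ are much smaller than $\delta$. Starting at $x$, concatenate such paths. On the $j$-th path $r$ is comparable to $2^jr(x)$, and $r_i\ge c\,(r_i(x)+2^jr(x))$. So we can continue until $r>\delta$, where $|\nabla t|\le Ch^{15/16}$. Integrating $|\nabla^2t|\le|A|$, we obtain
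\[
|\nabla t(x)|\le Ch^{15/16}+C\sum_i\sum_{j\ge0}\frac{b_i^{1/2}\,(2^jr(x))^{1/2}}{r_i(x)+2^jr(x)}\le C\sum_i\Big(\frac{b_i}{r_i(x)}\Big)^{1/2}.\qedhere
\]
\end{proof}

By Lemma \ref{tilt}, the limit catenoids have vertical axes and the limit planes at small indices are horizontal. Write $y_i=(p_i,t_i)$. Let $\rho_i=Rb_i$, where $R\le L$ tends to infinity so slowly that all errors from the convergence at the scales $b_i$ remain $o(1)$ on balls of radius $R^3b_i$, and that these balls are disjoint. Let $K_i$ be the part of $\Sigma\cap B_{2\rho_i}(y_i)$ over the disc $D_i$.

\begin{Le}\label{decomp}
We have $\rho_i=o(|p_i-p_j|)$ for $i\ne j$, and $\Sigma\setminus\bigcup K_i$ consists of two graphs $t=\pm u_\pm$ over $D$.
\end{Le}

\begin{proof}
On $\Sigma\setminus\bigcup K_i$ we have $|\nabla t|\le CR^{-1/2}$, so the projection to $\Sp$ is a local diffeomorphism there. The boundary of $K_i$ consists of two circles, each projecting bijectively onto $\partial D_i$. They lie on consecutive sheets of $\partial\Omega$, so $\nu_t$ has opposite signs on them.

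Glue a copy of $D_i$ to each circle. The result is a covering of $\Sp$ of degree two, that is, two copies of $\Sp$. By the sign of $\nu_t$, each copy contains exactly one of the two discs for every $i$. Hence the $D_i$ are disjoint and the rest consists of two graphs over $D$. The same argument with $R^2$ in place of $R$ gives the first claim.
\end{proof}

Put $\ba=\alpha+\max b_i$. For $u=u_\pm$ let $2\pi a_i^\pm$ be the flux of $\Phi$ out of $D_i$. Integrating $\Delta t=\nu_tH$ over $K_i$ gives $a_i^+-a_i^-=O(h\rho_i)$. For small $i$ we have $|a_i^\pm|\le\rho_i\le Lh^{3/2}$. For large $i$, the convergence to the catenoid gives $a_i^\pm=b_i(1+o(1))$ and
\begin{equation}\label{cat}
u_\pm=\pm t_i+a_i^\pm\log\big(2|\omega-p_i|/a_i^\pm\big)+o(b_i)\quad\text{on }T_i=\{\rho_i\le|\omega-p_i|\le2\rho_i\},
\end{equation}
with an error $o(b_i/\rho_i)$ in the gradient. Moreover $\frac12\int_{K_i}\nu_t^2\,d\mu$ is given by \eqref{neck} with $a_i=a_i^\pm$.

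\begin{Le}\label{lower}
There are constants $c_\pm$ and functions $w_\pm$ of mean zero with $\|w_\pm\|_{W^{2,2}}\le Ch$ such that
\begin{equation}\label{split}
u_\pm=c_\pm+\sum_ia_i^\pm G_{p_i}+w_\pm+o(\ba)\quad\text{in }L^\infty(D)\cap W^{1,2}(D).
\end{equation}
If $(a,p)$ denotes the family $(a_i^+,p_i)$ restricted to the large indices, then
\begin{equation}\label{low}
8\pi-\W(\Sigma)\le2\pi\RR_h(a,p)-Q(w_+)-Q(w_-)+o(\ba^2).
\end{equation}
\end{Le}

\begin{proof}
Consider one sheet and omit the sign. Since $\int_DH=-2\pi\sum a_i$, there is a function $w$ of mean zero with
\[
\Delta w=H\mathbf 1_D+\tfrac12\sum a_i\quad\text{on }\Sp .
\]
By Lemma \ref{height}, $\|w\|_{W^{2,2}}\le Ch$. The field $\Phi-\nabla U-\nabla w$ is divergence free on $D$ and has zero flux through every $\partial D_i$. So it equals $\nabla^\perp\psi$ for a function $\psi$ on $D$. The remainder $e=u-U-w$ satisfies, by Lemma \ref{tilt},
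\begin{equation}\label{cubic}
|\nabla e-\nabla^\perp\psi|=|\nabla u-\Phi|\le C\sum_i\big(b_i/|\omega-p_i|\big)^{3/2}.
\end{equation}
On $T_i$ we have $|\nabla(u-U)|=o(\ba/\rho_i)$. For large $i$ this follows from \eqref{cat} and Lemma \ref{decomp}; for small $i$ use $\rho_i=o(\ba)$ instead of \eqref{cat}. Together with $\|\nabla w\|_{L^4}\le Ch$ and \eqref{cubic} this yields
\[
\rho_i^{1/2}\big(\|\nabla e\|_{L^4(T_i)}+\|\nabla\psi\|_{L^4(T_i)}\big)=o(\ba).
\]
On $T_i$, cut off $e$ and $\psi$ to their mean values, and extend them by these constants to $D_i$. We obtain functions $\tilde e,\tilde\psi$ on $\Sp$, with $e-\tilde e=o(\ba)$ in $L^\infty(D)\cap W^{1,2}(D)$.

The field $Z=\nabla\tilde e-\nabla^\perp\tilde\psi$ vanishes on $D_i$, has $L^4$-norm $o(\ba\rho_i^{-1/2})$ on $T_i$, and obeys \eqref{cubic} elsewhere. Since $R\to\infty$, it follows that
\[
\sup_{\omega'}\int_{\Sp}\frac{|Z(\omega)|}{|\omega-\omega'|}\,d\omega+\|Z\|_{L^2}=o(\ba),\qquad\|Z\|_{L^{4/3}}\le Ch^{5/4}.
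\]
Let $c$ be the mean of $\tilde e$. From $\Delta\tilde e=\diver Z$ we conclude that $\tilde e-c=o(\ba)$ in $L^\infty\cap W^{1,2}$. This proves \eqref{split}. Furthermore
\[
\int\nabla U\cdot\nabla\tilde e=-2\pi\sum a_i(\tilde e(p_i)-c)=o(\ba^2),\qquad\int\nabla w\cdot\nabla\tilde e=\int\nabla w\cdot Z=O(h^{9/4}).
\]
As $\|\nabla u\|_{L^2(T_i)}\le C\ba$, we obtain $\int_D|\nabla u|^2=\int_D|\nabla(U+w)|^2+o(\ba^2)$. By \eqref{graph}, the sheet therefore has energy at least $|D|-\mathcal D-o(\ba^2)$.

A small index contributes $o(\ba)$ to each $S_j$, and $o(\ba^2)$ to \eqref{def1} and to $\sum|D_i|$. So the small indices may be discarded. For the large ones, \eqref{bdry}, \eqref{cat} and \eqref{split} give \eqref{match} with $c_\pm$ and $\pm t_i$. Add the energies of the two sheets and of the $K_i$, and apply \eqref{def2}. Since $a_i^+-a_i^-=O(h\rho_i)$, the terms with $t_i$ cancel up to $o(\ba^2)$, and we get \eqref{low} with $\frac12(c_++c_-)$ in place of $h$. Finally
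\begin{equation}\label{vol}
8\pi h=|\Omega|=\int_D(u_++u_-)+O(h^2)=4\pi(c_++c_-)+o(\ba),
\end{equation}
which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $m\le n$ be the number of large indices, and put $x_i=a_i^+/\alpha\le CL$. Combine \eqref{low} and \eqref{Rx} with Lemma \ref{upper}. Using only $|p_i-p_j|\le2$ and $Q\ge0$, we get
\[
(n-m)L+L\sum_i(x_i-1)^2\le C\Big(1+\sum_ix_i^2\Big)\log L .
\]
Hence $m=n$ and $x_i\to1$. In particular there are no small indices, and $\ba\le C\alpha$. The same comparison now gives
\begin{equation}\label{final}
-\sum_{i\ne j}x_ix_j\log|p_i-p_j|+L\sum_i(x_i-1)^2+\frac{Q(w_+)+Q(w_-)}{2\pi\alpha^2}\le E_n+o(1).
\end{equation}
So the $p_i$ stay apart and converge to a Fekete configuration $\bar p$. Inserting this into \eqref{low} gives the lower bound for $\W(\Sigma)$ that matches Lemma \ref{upper}. Every sequence $\sigma_k\to0$ has a subsequence of this kind, so the theorem follows.
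\end{proof}

Let $\EE[u]$ be the Euler--Lagrange operator of the energy of the graph $t=u$. It involves only derivatives of $u$, vanishes on constants, and has the linearization $\frac12\PP$ there. Let $\FF_\pm[u]$ be the Euler--Lagrange operator of the Euclidean area $\int e^{\pm2u}\sqrt{1+|\nabla u|^2}$. On the sheets, \eqref{EL} reads
\begin{equation}\label{ELu}
\EE[u_\pm]=\Lambda e^{\pm3u_\pm}+\gamma\,\FF_\pm[u_\pm].
\end{equation}

\begin{proof}[Proof of Theorem \ref{T2}]
Part (a) has just been shown. By \eqref{final} we have $Q(w_\pm)=o(\alpha^2)$, so $w_\pm$ is a linear function up to $o(\alpha)$ in $W^{2,2}$. Away from the $\bar p_i$, \eqref{split} then gives $\PP u_\pm/\alpha\to-n$ in distributions. By interpolation, $\EE[u_\pm]=\frac12\PP u_\pm+O(h^{3/2})$ there. Thus \eqref{ELu} implies
\begin{equation}\label{Lam}
\Lambda/\alpha\to-n/2 .
\end{equation}
In particular $\Lambda\ne0$. Test \eqref{EL} with the conformal Killing field $2\langle x,e\rangle x-|x|^2e$. Its divergence is $6\langle x,e\rangle$ and its tangential divergence is $4\langle x,e\rangle$. We obtain
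\begin{equation}\label{bary}
\int_\Omega x\,dx=h\int_\Sigma x\,d\mathcal H^2=0 .
\end{equation}
Therefore $\int_D(u_++u_-)\omega=O(h^2)$. By Lemma \ref{height}, also $\int_D(u_+-u_-)\ell=O(h^2)$ for affine $\ell$. With \eqref{vol} this gives $c_\pm=h+o(\alpha)$. Since $\int G_p\,\omega=-\pi p$ and $\int\langle p,\omega\rangle\omega=\frac{4\pi}3p$, it also gives $w_\pm=\frac34\alpha\sum\langle\bar p_i,\cdot\rangle+o(\alpha)$. So $(u_\pm-h)/\alpha\to v$ locally uniformly, and smoothly by elliptic estimates for \eqref{ELu}.
\end{proof}

We record two consequences. Write now $r=\min|\omega-p_i|$. The graphs extend to $\{r\ge\frac32\alpha\}$, and
\begin{equation}\label{est}
r^{j-1}|\nabla^ju_\pm|\le C_j(\alpha/r)^{1/4}\quad(j\ge1),\qquad\int_\Sigma|\nabla t|\,d\mu\le C\alpha .
\end{equation}
The first estimate follows by interpolation between Lemma \ref{tilt} and Lemma \ref{blow}(ii). The second follows from \eqref{split}.

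\section{Uniqueness and symmetry}

By Section 3, for a normalized minimizer with small $\sigma$ the set $\{\nu_t=0\}$ consists of $n$ closed curves, the waists of the necks. From now on $y_i$ denotes the Euclidean barycentre of the $i$-th waist, and $p_i=y_i/|y_i|$. This changes the earlier points by $o(\alpha)$ and makes them equivariant under $O(3)$.

\begin{Prop}\label{uniq}
Let $\Sigma,\Sigma'\in\M_{g,\sigma_k}$ be normalized minimizers with $\sigma_k\to0$. Assume that their neck positions $p,p'$ converge to the same nondegenerate Fekete configuration $\bar p$, and that
\begin{equation}\label{gauge}
\Big|\sum_ip_i\times p_i'\Big|\le o(1)\,|p-p'| .
\end{equation}
Then $\Sigma=\Sigma'$ for large $k$.
\end{Prop}

\begin{proof}
Assume that $\Sigma\ne\Sigma'$ along a subsequence. We measure the difference by a number $N>0$ and show that each term in $N$ is $o(N)$.

\medskip\noindent\emph{Step 1: The size of the difference.}
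Let $O_i$ be the rotation of least angle with $O_ip_i'=p_i$, and choose $\tau_i$ with $e^{\tau_i}O_iy_i'=y_i$. Near the $i$-th neck we compare $\Sigma$ with $\Sigma_i'=e^{\tau_i}O_i\Sigma'$. Their graph functions differ by
\[
\phi_i^\pm=u_\pm-u_\pm'\circ O_i^{-1}\mp\tau_i .
\]
The surfaces $(\Sigma-y_i)/\alpha$ and $(\Sigma_i'-y_i)/\alpha$ are normal graphs of functions $z_i,z_i'\to0$ over compact parts of the unit catenoid with axis $\R p_i$. Let $\mathcal C$ be its part within distance $3$ of the axis. Fix a small $\rho_0>0$ and put
\[
N=|\Lambda-\Lambda'|+\alpha|p-p'|+\sum_\pm\sup_{r\ge\rho_0}|u_\pm-u_\pm'|+\sum_{i,\pm}\sup_{2\alpha\le|\omega-p_i|\le2\rho_0}r|\nabla\phi_i^\pm|+\alpha\sum_i\sup_{\mathcal C}|z_i-z_i'| .
\]
Then $N>0$. We have $\phi_i^\pm=O(N)$ at $r=2\alpha$, and $\phi_i^\pm\pm\tau_i=O(N)$ at $r=2\rho_0$. Integrating the gradient gives
\begin{equation}\label{log}
|\tau_i|\le CNL,\qquad|u_\pm-u_\pm'\circ O_i^{-1}|\le CN\log(1/r)\quad\text{for }2\alpha\le|\omega-p_i|\le2\rho_0 .
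\end{equation}
The multipliers of $\Sigma_i'$ are $e^{-3\tau_i}\Lambda'$ and $e^{-2\tau_i}\gamma'$. By \eqref{Lam} they differ from those of $\Sigma$ by $O(N)$.

Subtract the equations \eqref{ELu} for $\Sigma$ and $\Sigma_i'$, and recall that $\EE$ involves only derivatives. By \eqref{est} and scaled interior estimates we obtain, on the annulus in \eqref{log},
\begin{equation}\label{lin}
r^j|\nabla^j\phi_i^\pm|\le C_jN\quad(j\ge1),\qquad r^4|\PP\phi_i^\pm|\le CN\eta,\qquad\eta:=(\alpha/r)^{1/4}+r^{1/4}.
\end{equation}
Pass to a subsequence such that, smoothly on compact sets,
\[
\frac{\Lambda-\Lambda'}N\to\bar\Lambda,\qquad\frac{\alpha(p_i-p_i')}N\to q_i,\qquad\frac{u_\pm-u_\pm'}N\to\phi_\pm,\qquad\frac{\alpha(z_i-z_i')}N\to\zeta_i .
\]
Here $\PP\phi_\pm=2\bar\Lambda$ on the punctured sphere. Also $\frac\alpha N\log O_i$ converges to a rotation field $Y_i$ with $Y_i(\bar p_i)=q_i$. On a punctured neighbourhood of $\bar p_i$ we have
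\[
(u_\pm-u_\pm'\circ O_i^{-1})/N\to f_i^\pm:=\phi_\pm+Y_i\cdot\nabla v .
\]

\medskip\noindent\emph{Step 2: The necks.}
Linearizing \eqref{EL} at the catenoid gives $J^2\zeta_i=0$, where $J=\Delta+|A|^2$. Use the standard coordinates $(s,\theta)$, in which the distance to the axis is $\cosh s$. By \eqref{lin}, $\zeta_i=O(1+|s|)$ and $J\zeta_i=O((1+|s|)e^{-2|s|})$. The Jacobi fields in the Fourier modes $0$, $1$ and $m\ge2$ are spanned by
\[
\tanh s,\ \ 1-s\tanh s;\qquad\frac1{\cosh s},\ \ \sinh s+\frac s{\cosh s};\qquad(m\mp\tanh s)e^{\pm ms}.
\]
No nonzero Jacobi field decays as fast as $J\zeta_i$ on both ends. So $J\zeta_i=0$, and by its growth $\zeta_i$ comes from a translation and a dilation.

The barycentre of the rescaled waist is a $C^1$-function of $(\alpha,z)\in\R\times C^3(\mathcal C)$ near $(0,0)$, and it vanishes at both $z_i$ and $z_i'$. Its differential therefore vanishes on $\zeta_i$. This excludes the translation, so $\zeta_i=c_*(s\tanh s-1)$ for a constant $c_*$.

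In a stereographic coordinate $z$ centred at $p_i$, \eqref{lin} and Lemma \ref{annulus} give
\[
\phi_i^\pm/N=c_0^\pm+c_1^\pm\log|z|+\operatorname{Re}\big(c_2^\pm z^2/|z|^2\big)+O(\eta),
\]
with bounded $c_1^\pm,c_2^\pm$ and the corresponding estimate for $r\nabla\phi_i^\pm$. Comparing with $\zeta_i$ on the two ends of the catenoid, we find $c_2^\pm\to0$ and $c_1^\pm\to c_*$. But $\phi_i^++\phi_i^-$ is $O(N)$ on both boundary circles of the annulus, so $c_1^++c_1^-=O(1/L)$. Thus $c_*=0$, and
\begin{equation}\label{neckres}
\zeta_i=0,\qquad r|\nabla\phi_i^\pm|\le N\big(C\eta+o(1)\big).
\end{equation}
In particular $f_i^\pm=\text{const}+O(r^{1/4})$. Hence the distribution $\PP f_i^\pm-2\bar\Lambda$, which is supported at $\bar p_i$, is a combination of $\delta_{\bar p_i}$ and its first derivatives.

\medskip\noindent\emph{Step 3: The singularities are removable.}
Fix $i$ and a cutoff function $\chi(\omega)$ supported in $\{|\omega-\bar p_i|<\rho_0\}$, with $\chi=1$ near $\bar p_i$. For a function $f$ defined outside a small disc around $\bar p_i$, let $\tilde f$ be obtained by cutting off $f$ to its mean over a fixed small circle, in such a way that $\tilde f=f$ near the closure of $\{\chi\ne1\}$.

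Let $X=X^t\partial_t+X^\omega$ be a conformal Killing field. Up to a topological constant, $\W$ equals $\frac12\int|A^\circ|^2d\mu$, and this integrand is pointwise conformally invariant. So $\delta\W(\chi X)$ is an integral over the part of $\Sigma$ over $\operatorname{spt}\nabla\chi$. The same holds for the graphs of $\pm\tilde u_\pm$, which have no neck. Therefore
\begin{equation}\label{noether}
\delta\W(\chi X)=\sum_\pm\int\chi\,\EE[\tilde u_\pm]\,\xi_\pm,\qquad\xi_\pm=\big(\pm X^t-X^\omega\cdot\nabla\tilde u_\pm\big)\big|_{t=\pm\tilde u_\pm}.
\end{equation}
For a linear function $\ell$ on $\Sp$ consider the conformal Killing fields
\[
X_1=\ell\cosh t\,\partial_t-\sinh t\,\nabla\ell,\qquad X_2=\ell\sinh t\,\partial_t-\cosh t\,\nabla\ell .
\]
They give $\xi_\pm=\pm\ell+o(1)$ and $\xi_\pm=h\ell+O(\alpha)$, respectively.

Test \eqref{EL} with $\chi X$ on both $\Sigma$ and $O_i\Sigma'$, and subtract. We have $\EE[\tilde u_\pm]=O(\alpha)$, and the $\xi_\pm$ of the two surfaces differ by $O(N)$. So the difference of the values of $\delta\W(\chi X)$ is
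\[
N\sum_\pm\int\chi\,\big(\tfrac12\PP\tilde f_i^\pm+o(1)\big)\,\xi_\pm+O(\alpha N).
\]
By \eqref{log} and \eqref{lin}, the values of $\delta\V(\chi X)$ and of $\delta\Ar(\chi X)$ differ by $O(N)$; the region $r\le2\alpha$ contributes only $O(\alpha N)$. Hence the difference of the right sides of \eqref{EL} is
\[
(\Lambda-\Lambda')\big(\delta\V(\chi X)-\tfrac32h\,\delta\Ar(\chi X)\big)+O(\alpha N).
\]
For $X_1$ the bracket is $O(h)$. For $X_2$ we have $\delta\V(\chi X_2)=2h\int\chi\ell+o(h)$, and $\delta\Ar(\chi X_2)=o(1)$ because $X_2$ is tangent to $\Sp$. Divide by $N$ in the first case and by $hN$ in the second, and use $\alpha=o(h)$. The two resulting equations say that
\[
\int\chi\,\ell\,\big(\PP\tilde f_i^\pm-2\bar\Lambda\big)=0\quad\text{for both signs.}
\]
Since $\PP\ell=0$, the left side is the pairing of $\PP f_i^\pm-2\bar\Lambda$ with $\chi\ell$. Linear functions realize every $1$-jet at $\bar p_i$. So this distribution vanishes, and $f_i^\pm$ is smooth at $\bar p_i$.

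It follows that $\psi_\pm=\phi_\pm+\sum_jY_j\cdot\nabla G_{\bar p_j}$ is smooth on $\Sp$ and satisfies $\PP\psi_\pm=2\bar\Lambda$. Hence $\bar\Lambda=0$ and $\psi_\pm$ is affine. In other words, if $p(s)$ is a curve through $\bar p$ with velocity $q$, then
\begin{equation}\label{phi}
\phi_\pm=\frac d{ds}\Big|_{s=0}\Big(\sum_jG_{p_j(s)}+s\psi_\pm\Big).
\end{equation}

\medskip\noindent\emph{Step 4: The positions.}
Let $Y$ be a rotation field. It also preserves area and volume, so the argument for \eqref{noether} applies to all terms of \eqref{EL}:
\[
\sum_\pm\int\chi\,\big(\EE[\tilde u_\pm]-\Lambda e^{\pm3\tilde u_\pm}-\gamma\FF_\pm[\tilde u_\pm]\big)\,Y\cdot\nabla\tilde u_\pm=0 .
\]
Subtract the same identity for $\Sigma'$ and divide by $\alpha N$. Using \eqref{Lam} and $\bar\Lambda=0$, we obtain
\begin{equation}\label{DB}
d\mathcal B(v)(\phi_++\phi_-)=0,\qquad\text{where }\mathcal B(f)=\int\chi\,(\PP\tilde f+n)\,Y\cdot\nabla\tilde f .
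\end{equation}
Since $\PP$ is symmetric and commutes with $Y\cdot\nabla$, the value $\mathcal B(f)$ does not depend on how $f$ is extended smoothly inside $\{\chi=1\}$.

Let $f=G_{p_i}+f_0$, where $f_0=\sum_{j\ne i}G_{p_j}+\ell$, the configuration $p$ is arbitrary near $\bar p$, and $\ell$ is affine. Extend $f$ by smoothing $G_{p_i}$ radially. The term quadratic in $G_{p_i}$ vanishes by symmetry. Moreover $\PP G_{p_i}+1=2\pi(\Delta+2)\delta_{p_i}$, and $\PP f_0=1-n$ near $p_i$. This gives
\[
\mathcal B(f)=2\pi\,Y\cdot\nabla(\Delta+2)f_0\,(p_i)=-2\pi\,Y(p_i)\cdot\nabla_{p_i}E(p).
\]
As $i$ and $Y$ are arbitrary, \eqref{phi} and \eqref{DB} show that $q$ lies in the kernel of the Hessian of $E$ at $\bar p$. By nondegeneracy, $q_i=e\times\bar p_i$ for some $e\in\R^3$. Then \eqref{gauge} yields $\sum|q_i|^2=\langle e,\sum\bar p_i\times q_i\rangle=0$. So $\alpha|p-p'|=o(N)$, all $Y_i$ vanish, and the $\phi_\pm$ are affine.

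\medskip\noindent\emph{Step 5: The normalization.}
Let $F$ be one of the functions $1,x_1,x_2,x_3$. Its Euclidean integrals over $\Sigma$ and $\Sigma'$ agree. By \eqref{bary}, so do its integrals over $\Omega$ and $\Omega'$.

Let $\chi_\rho(\omega)$ be a cutoff function at a small fixed scale $\rho$ around $\bar p_i$. By \eqref{est}, \eqref{log} and \eqref{lin}, the surface and volume integrals of $\chi_\rho F$ for $\Sigma$ and for $O_i\Sigma'$ differ by at most $N(C\rho+o(1))$. Rotating $\Sigma'$ into $O_i\Sigma'$ has normal speed at most $C|p-p'|\,|\nabla t|$. By the first variation formula, Lemma \ref{height} and \eqref{est}, the rotation changes these integrals by at most
\[
C|p-p'|\int_{\Sigma'}|\nabla t|\big(1+|H|+|\nabla t|/\rho\big)d\mu\le C|p-p'|\,(\alpha+h^2/\rho)=o(N).
\]
The remaining parts of the integrals are computed from the graphs. Divide by $N$, and let first $k\to\infty$ and then $\rho\to0$. The surface integrals give $\int(\phi_+-\phi_-)\ell=0$ and the volume integrals give $\int(\phi_++\phi_-)\ell=0$, for all affine $\ell$. Thus $\phi_\pm=0$.

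We have shown that $\bar\Lambda$, $q$, $\phi_\pm$ and $\zeta_i$ vanish. By \eqref{neckres}, also $\sup r|\nabla\phi_i^\pm|=o(N)$. So every term in the definition of $N$ is $o(N)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
It suffices to argue along arbitrary sequences $\sigma_k\to0$. Let $\Sigma,\Sigma'$ be normalized minimizers. By Theorem \ref{T2} we may apply orthogonal maps so that $p,p'\to\bar p$. Rotate $\Sigma'$ further so that $\sum|p_i-p_i'|^2$ is least. Then $\sum p_i\times p_i'=0$, and Proposition \ref{uniq} gives $\Sigma=\Sigma'$. This proves uniqueness.

The symmetry group $\Gamma_k$ of $\Sigma$ fixes the barycentre $0$ and permutes the $p_i$. If $n=1$, apply Proposition \ref{uniq} to $\Sigma'=S\Sigma$ for arbitrary $S=S_k\in O(3)$ fixing $p_1$. It shows that $\Gamma_k$ is the whole stabilizer of $p_1$.

If $n=2$, write $p_{1,2}=m\pm d$, where $m\perp d$ and $m\to0$. Let $S\in O(3)$ preserve the line $\R d$. After relabelling, $S\Sigma$ has the neck positions $p_{1,2}'=Sm\pm d$. Since $\sum p_i\times p_i'=2m\times(Sm-m)$, condition \eqref{gauge} holds. So $\Gamma_k$ is the stabilizer of $\R d$.

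If $n\ge3$, the symmetry group $\Gamma$ of $\bar p$ is finite, and all limits of elements of $\Gamma_k$ lie in $\Gamma$. An element of $\Gamma_k$ close to the identity fixes every $p_i$, so it is the identity. For $S\in\Gamma$, the uniqueness argument gives rotations $O_k\to\mathrm{id}$ with $O_kS\Sigma=\Sigma$. Hence $S\mapsto O_kS$ is an isomorphism $\Gamma\to\Gamma_k$ close to the inclusion. Nearby orthogonal representations of a finite group are conjugate.

The hypothesis for the genera listed is verified in Lemma \ref{fekete}.
\end{proof}

\appendix
\section*{Appendix}

\section{Quoted results}

Here all quantities are Euclidean, and surfaces are closed.

\begin{itemize}
\item[(A1)] (Simon \cite{Si}) A connected surface satisfies $\operatorname{diam}^2\le C\Ar\,\W$. For concentric balls of radii $\tau\le\rho$ and $\delta\in(0,1]$,
\[
\tau^{-2}\mathcal H^2(\Sigma\cap B_\tau)\le(1+\delta)\rho^{-2}\mathcal H^2(\Sigma\cap B_\rho)+C_\delta\int_{\Sigma\cap B_\rho}|\vec H|^2 .
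\]
\item[(A2)] (White \cite{Wh}) If surfaces converge to an integral varifold with locally bounded first variation, then they converge as flat chains mod $2$ to the mod $2$ reduction of that varifold.
\item[(A3)] (\cite[Section 4 and Appendix A]{Schy}) A nonzero, compactly supported integral $2$-varifold in $\R^3$ with $\W\le4\pi$ is a round sphere of multiplicity one.
\item[(A4)] (Simon \cite{Si}; see \cite[Appendix B]{Schy}) Let $\Sigma$ have bounded area ratios, let $x\in\Sigma$, and let $\int_{\Sigma\cap B_\rho(x)}|A|^2\le\varepsilon^2$ with $\varepsilon$ small. Then for some $\tau\in(\frac\rho4,\frac\rho2)$ the component of $\Sigma\cap B_\tau(x)$ through $x$ is a disc. It consists of a graph over a connected planar domain, with gradient at most $C\varepsilon^{1/6}$, and of discs whose diameters sum to at most $C\varepsilon^{1/2}\rho$.
\item[(A5)] (\cite{KS}, \cite[Appendix 1]{KL}) Let $\Sigma$ have bounded area ratios and solve \eqref{EL} with bounded $\Lambda$ and $\gamma$. If $\rho\le1$ and $\int_{\Sigma\cap B_\rho}|A|^2\le\varepsilon_0$, then $\rho^{j+1}|\nabla^jA|\le C_j$ on $\Sigma\cap B_{\rho/2}$.
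\item[(A6)] (Schoen \cite{Scho}) A connected, complete, embedded minimal surface in $\R^3$ with finite total curvature and at most two ends is a plane or a catenoid.
\end{itemize}

\section{Fekete configurations}

\begin{Le}\label{fekete}
For $n\le6$ and $n=12$ the Fekete configuration is unique up to $O(3)$ and nondegenerate. It is, respectively, a point, an antipodal pair, an equilateral triangle on a great circle, the regular tetrahedron, the triangular bipyramid, the regular octahedron and the regular icosahedron.
\end{Le}

\begin{proof}
The case $n=1$ is trivial. Uniqueness is contained in \cite{CK} for $n=2,3,4,6,12$ and in \cite{DLT} for $n=5$. We check nondegeneracy.

Let $n\ne5$ and write $E=\sum_{i\ne j}f(\langle p_i,p_j\rangle)$ with $f(c)=-\frac12\log(2-2c)$. Let $f_1$ be the Hermite polynomial which matches $f$ and $f'$ at the inner products occurring in the configuration. By \cite{CK}, the configuration also minimizes $\sum_{i\ne j}f_1(\langle p_i,p_j\rangle)$. All derivatives of $f$ are positive, so $f-f_1\ge0$ has positive second derivative at these inner products.

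Hence a kernel vector $q$ satisfies $\langle q_i,p_j\rangle+\langle p_i,q_j\rangle=0$ for all $i,j$. If the $p_i$ span $\R^3$, then $q$ is an infinitesimal rotation. For $n=2,3$ the energy of $f_1$ is a constant plus a positive multiple of $|\sum p_i|^2$. So in addition $\sum q_i=0$, and the same conclusion follows.

For $n=5$, displace the poles by horizontal vectors $s\pm d$. Displace the equatorial points $e_j$ by $z_j$ vertically and by $\theta_j$ along the unit tangent $e_j^\perp$ of the equator. Along geodesics, the second derivative of $E$ is
\[
\sum_{i<j}\Big(\frac{c_{ij}''}{1-c_{ij}}+\frac{(c_{ij}')^2}{(1-c_{ij})^2}\Big),\qquad c_{ij}=\langle p_i,p_j\rangle .
\]
With $\bar\theta$ the mean of the $\theta_j$, this equals
\[
2|s|^2+2\sum_j\big(\theta_j-\bar\theta+\langle s,e_j^\perp\rangle\big)^2+2\sum_j\big(z_j+\langle d,e_j\rangle\big)^2+\frac23\Big(\sum_jz_j\Big)^2 .
\]
The kernel is parametrized by $(d,\bar\theta)$. It has dimension three, so it consists of rotations.
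\end{proof}

\section{Almost biharmonic functions on annuli}

\begin{Le}\label{annulus}
Let $0<\delta<e^{-4}$ and $\eta=(\delta/|z|)^{1/4}+|z|^{1/4}$. Suppose that on $\{\delta\le|z|\le1\}\subset\mathbb C$ we have $|z|^j|\nabla^j\phi|\le1$ for $1\le j\le4$, and $|z|^4|\Delta^2\phi|\le\eta$. Then
\[
\phi=c_0+c_1\log|z|+\operatorname{Re}\big(c_2z^2/|z|^2\big)+\varrho,\qquad|\varrho|+|z||\nabla\varrho|\le C\eta,
\]
where $|c_1|+|c_2|\le C$ and $C$ is independent of $\delta$.
\end{Le}

\begin{proof}
Write $z=e^{s+i\theta}$. On the Fourier mode $m$, the operator $|z|^4\Delta^2$ is the product of the four factors $\partial_s-\lambda$ with $\lambda=\pm m$ and $\lambda=2\pm m$. On the space $e^{\pm s/4}L^\infty(\R)$ each factor has an inverse of norm at most $C/(1+|m|)$. Summing over $m$, we can solve $|z|^4\Delta^2\psi=f$ on $\R\times\mathbb S^1$ whenever $|f|\le e^{\pm s/4}$, with $|\psi|+|z||\nabla\psi|\le Ce^{\pm s/4}$.

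Subtract from $\phi$ a function $c+c's$ with $|c'|\le1$, so that its means over the two boundary circles vanish. Then $\phi$ is bounded within $s$-distance $1$ of these circles. Cut it off there and extend it by zero. Now $|z|^4\Delta^2\phi=f_1+f_2$, where $|f_1|\le C(\delta/|z|)^{1/4}$ and $|f_2|\le C|z|^{1/4}$. Let $\psi_1,\psi_2$ be the corresponding solutions.

The function $\phi-\psi_1-\psi_2$ is biharmonic on $\mathbb C\setminus\{0\}$ and is $O(e^{|s|/4})$. So only the root $\lambda=0$ occurs in it, and it is a combination of $1$, $s$, $\cos2\theta$ and $\sin2\theta$. This gives the expansion, since $\eta\ge c>0$ where we cut off. The bound for $c_1$ and $c_2$ follows from $|z||\nabla\phi|\le1$.
\end{proof}

\end{document}
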